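\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}

\begin{document}

\title[Positive Measure Spectrum for Rough Potentials]{Positive Measure Spectrum for Quasi-Periodic Schr\"odinger Operators with Rough Potentials and Arbitrary Frequencies}
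\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every H\"older continuous function $g$ on a torus of any dimension, and for every frequency vector, the spectrum of the quasi-periodic Schr\"odinger operator with sampling function $\lambda g$ has Lebesgue measure $\lambda(\max g-\min g)+o(\lambda)$ as $\lambda\to\infty$, uniformly in the frequency. Thus zero-measure spectrum, which persists at all couplings for many discontinuous sampling functions, cannot do so for a H\"older continuous one. At arbitrary coupling we show that, apart from a set of Hausdorff dimension zero, every energy in the spectrum with positive Lyapunov exponent is a Lebesgue density point of the spectrum. We also prove that in the regime of positive exponents the measure of the spectrum is continuous in the frequency for every H\"older exponent, which answers a question of Jitomirskaya and Mavi.
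\end{abstract}

\maketitle

\section{Introduction}

This paper is about the circumstances in which a quasi-periodic Schr\"odinger operator can have spectrum of zero Lebesgue measure. We identify an obstruction that needs very little regularity of the potential and no arithmetic assumption on the frequencies.

We begin with the setting. Given $d\in\N$, $\alpha,\omega\in\TT^d=\R^d/\Z^d$, and a bounded function $g:\TT^d\to\R$, let
$$
[H_{\alpha,g,\omega}\psi](n)=\psi(n+1)+\psi(n-1)+g(\omega+n\alpha)\psi(n)
$$
act in $\ell^2(\Z)$. For continuous $g$ we set
$$
\Sigma_{\alpha,g}=\bigcup_{\omega\in\TT^d}\spec(H_{\alpha,g,\omega}).
$$
We call $\alpha$ \emph{minimal} if the translation by $\alpha$ is minimal. In that case all the operators $H_{\alpha,g,\omega}$ have spectrum $\Sigma_{\alpha,g}$, and we write $L_{\alpha,g}(E)$ for the Lyapunov exponent.

Zero-measure spectrum is common when $g$ is allowed to be discontinuous. Damanik and Lenz \cite{DL06a,DL06b} (for $d=1$ and every irrational $\alpha$) and Chaika, Damanik, Fillman, and Gohlke \cite{CDFG22} (for $d=2$ and almost every $\alpha$) showed that every continuous function is a uniform limit of finitely valued functions whose almost sure spectrum is a null set. These examples have two notable features. The spectrum remains a null set when $g$ is replaced by $\lambda g$, for any $\lambda\neq0$, and the Lyapunov exponent vanishes on it.

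The almost Mathieu operator behaves differently. If $g(\omega)=2\cos(2\pi\omega)$ and $\alpha$ is irrational, then $\Leb(\Sigma_{\alpha,\lambda g})=4\bigl|1-|\lambda|\bigr|$; see \cite{AK06,AMS90,JK02,L94}. The authors of \cite{CDFG22} draw attention to this contrast: in the continuous examples known to them, zero measure is destroyed by a change of the coupling constant. One would like to know whether this is an accident of the examples or a general law.

Lower bounds on the measure of the spectrum have been obtained for several classes of regular potentials. For analytic $g$ with positive Lyapunov exponent and Diophantine $\alpha$, see Bourgain \cite{B05} and Damanik, Goldstein, Schlag, and Voda \cite{DGSV18} for $d=1$; for several frequencies at large coupling, see \cite{GSV19}. At large coupling and with $d=1$, Sinai \cite{S87} treated $C^2$ functions of cosine type and Eliasson \cite{E97} treated Gevrey functions obeying a transversality condition, both for Diophantine $\alpha$. The result closest to ours is due to Bjerkl\"ov \cite{Bj05}. He obtained a lower bound for every non-constant $g\in C^1(\TT)$ and large $\lambda$, after removing a $\lambda$-dependent set of frequencies of small measure. These proofs rely on large deviation estimates or on transversality, and neither is available for a general H\"older continuous function.

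\begin{defin}
We write $\osc g=\max g-\min g$. For $0<\gamma\le1$, $\|g\|_{C^\gamma}$ is the sum of $\|g\|_\infty$ and the $\gamma$-H\"older constant of $g$. We say that $g$ is \emph{log-H\"older of order $A$} if $|g(\omega)-g(\omega')|\le M\bigl(\log(e/|\omega-\omega'|)\bigr)^{-A}$ for some $M$ and all $0<|\omega-\omega'|\le1$.
\end{defin}

\begin{thm}\label{t.large}
Let $d\in\N$, $0<\gamma\le1$, $M\ge1$, and $c=\gamma/(16d(d+2))$. There is $C=C(d,\gamma,M)$ such that for every $g$ with $\|g\|_{C^\gamma}\le M$, every $\alpha\in\TT^d$, and every $\lambda\ge1$,
$$
\Leb\bigl(\lambda g(\TT^d)\setminus\Sigma_{\alpha,\lambda g}\bigr)\le C\lambda^{1-c}.
$$
In particular,
$$
\lambda\osc g-C\lambda^{1-c}\le\Leb(\Sigma_{\alpha,\lambda g})\le\lambda\osc g+4 .
$$
If $g$ is merely log-H\"older of order $144$, the same holds with $C\lambda^{1-c}$ replaced by $C(g)\,\lambda\,(\log e\lambda)^{-18}$.
\end{thm}

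The second result holds at every coupling.

\begin{thm}\label{t.density}
Let $\alpha\in\TT^d$ be minimal and let $g$ be H\"older continuous. There is a set $\mathcal E\subset\R$ of Hausdorff dimension zero such that for every $E\in\Sigma_{\alpha,g}\setminus\mathcal E$ with $L_{\alpha,g}(E)>0$ and every $n\in\N$,
$$
\Leb\bigl((E-s,E+s)\setminus\Sigma_{\alpha,g}\bigr)=O(s^n)\qquad\text{as }s\downarrow0 .
$$
\end{thm}

\begin{cor}\label{c.main}
Let $\alpha\in\TT^d$ be minimal and let $g$ be H\"older continuous.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $I$ is an open interval and $\Leb(\Sigma_{\alpha,g}\cap I)=0$, then $L_{\alpha,g}$ vanishes on $\Sigma_{\alpha,g}\cap I$ outside a set of Hausdorff dimension zero.
\item With $c$ as in Theorem~\ref{t.large} and $C$ independent of $\alpha$, for $\lambda\ge1$ we have
$$
\Leb\{E\in\Sigma_{\alpha,\lambda g}:L_{\alpha,\lambda g}(E)\ge\tfrac12\log\lambda\}\ge\lambda\osc g-C\lambda^{1-c}.
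$$
\end{enumerate}
\end{cor}

Since our estimates are uniform in the frequency, they also control its approximation, by rational vectors or otherwise.

\begin{thm}\label{t.cont}
Let $\alpha\in\TT^d$ be minimal and let $\alpha_n\to\alpha$ be any sequence in $\TT^d$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $g_n\to g$ uniformly and $\sup_n\|g_n\|_{C^\gamma}<\infty$ for some $\gamma>0$, then
$$
\Leb\bigl((\Sigma_{\alpha_n,g_n}\,\triangle\,\Sigma_{\alpha,g})\cap\{L_{\alpha,g}>0\}\bigr)\to0 .
$$
\item There is a subsequence $(n_j)$ such that for every H\"older continuous $g$, the indicator function of $\Sigma_{\alpha_{n_j},g}$ converges to that of $\Sigma_{\alpha,g}$ almost everywhere on $\{L_{\alpha,g}>0\}$.
\end{enumerate}
\end{thm}

\begin{rem}
(a) By Theorem~\ref{t.large}, for a non-constant H\"older continuous $g$, the couplings $\lambda$ at which $\Sigma_{\alpha,\lambda g}$ is a null set form a bounded set, with a bound independent of $\alpha$. So the persistence found in \cite{CDFG22,DL06b} has no H\"older continuous counterpart, in any dimension. Those papers also show that some regularity assumption is necessary.

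(b) The criterion of \cite{DL06a} derives zero measure from the vanishing of the Lyapunov exponent on the spectrum. Corollary~\ref{c.main}(a) goes in the opposite direction. The set $\mathcal E$ in Theorem~\ref{t.density} cannot be dispensed with, because it must contain every gap edge at which the exponent is positive.

(c) Corollary~\ref{c.main}(b) shows that, for every non-constant H\"older continuous $g$ and every minimal $\alpha$, the Schr\"odinger cocycle at large coupling is non-uniformly hyperbolic for most energies in the range of the potential. The proofs do not use continuity of the Lyapunov exponent, which can fail even for smooth cocycles \cite{WY13}.

(d) For $d=1$ and $\gamma>1/2$, Jitomirskaya and Mavi \cite{JM14} proved the convergence in Theorem~\ref{t.cont}(b) along a suitable sequence of rational approximants. They asked whether $1/2$ is a sharp threshold for almost every frequency. Theorem~\ref{t.cont} shows that it is not. For analytic $g$ and $d=1$, see \cite{JK02,JMa12}.

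(e) Some ingredients of our proof have a history. We use Johnson's gap labelling \cite{J86}. Extracting growth of solutions from the Thouless formula and crude bounds on the density of states is in the spirit of Shamis and Spencer \cite{SS15}. Using a positive exponent to find places where the line can be cut is the idea behind \cite{JK02,JM14}.
\end{rem}

The proofs do not construct any spectrum; they bound the size of its complement. An energy $E$ in a gap has an integer label, the winding of the Weyl solution as $\omega$ goes around the torus. If a finite box has few eigenvalues near $E$, then it contains a stretch that prevents the Weyl solution from turning under small changes of $\omega$. If this happens at every phase, the label is bounded by a small power of $1/\dist(E,\Sigma_{\alpha,g})$, and there are few such gaps. Otherwise, eigenvalues cluster near $E$ at some phase. For Liouville frequencies such a cluster can move with the phase and sweep out all energies. We use an almost period of the translation to show that it cannot move across gaps, and this confines the remaining gap energies to a small set.

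Section~\ref{sec:prelim} fixes notation and recalls gap labelling. In Section~\ref{sec:scales} we show that, at a given resolution, finite-volume eigenvalue distributions depend on the length of the box in only a few ways. Section~\ref{sec:gaps} contains the main estimate, and Section~\ref{sec:proofs} deduces the results above from it. Section~\ref{sec:disc} comments on the hypotheses and on what is left open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Normalization and Notation}

We view $g$ as a periodic function on $\R^d$, take $\alpha\in[0,1)^d$, and write $|\cdot|$ for the maximum norm on $\R^d$. A \emph{modulus of order $A$} is a non-decreasing function $w:(0,1]\to(0,\infty)$ with
$$
s\le w(s)\le C_w\bigl(\log(e/s)\bigr)^{-A}
$$
for some $C_w$. The function $w(s)=s^\gamma$, $0<\gamma\le 1$, is a modulus of every order. Let $\calG_w$ be the set of $g:\TT^d\to[-1,1]$ with $|g(\omega)-g(\omega')|\le w(|\omega-\omega'|)$ whenever $0<|\omega-\omega'|\le1$. It is compact in $C(\TT^d)$.

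After division by a constant, each operator considered in the introduction has the form
\begin{equation}\label{e.H}
[H_\omega\psi](n)=h\psi(n+1)+h\psi(n-1)+g(\omega+n\alpha)\psi(n)
\end{equation}
with $0<h\le1$ and $g\in\calG_w$. We work with \eqref{e.H} from now on, and set
$$
\Sigma=\bigcup_\omega\spec(H_\omega)\subseteq[-3,3],\qquad\Gamma=\log(7/h)>1 .
$$
The standard basis of $\ell^2(\Z)$ is $(e_n)$. A \emph{dyadic} number is one of the form $2^{-j}$ with $j\ge0$. For $0<t\le1$ and $Z\subseteq\R$, the Hausdorff content $\calH^t(Z)$ is the infimum of $\sum_i|I_i|^t$ over countable covers of $Z$ by open intervals. It is countably subadditive, $\calH^1$ is outer Lebesgue measure, and $\calH^t(Z)=0$ implies $\dim_HZ\le t$.

\subsection{Eigenvalue Counting}

Let $X,X'$ be Hermitian matrices of equal size with spectra in $[-3,3]$. We will often use two consequences of the min-max principle. First, their ordered eigenvalues differ by at most $\|X-X'\|$. Second, their eigenvalue counting functions differ by at most $\rank(X-X')$. Hence, for a Lipschitz function $f$ with total variation $\Var f$ on $[-3,3]$,
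\begin{equation}\label{e.rank}
|\tr f(X)-\tr f(X')|\le\rank(X-X')\Var f .
\end{equation}
Cutting one bond of a tridiagonal matrix is a perturbation of rank two.

For an interval $B\subset\Z$, let $H_{\omega,B}$ be the restriction of $H_\omega$ to $B$. Let $\nu_{q,\omega}$ be the normalized eigenvalue counting measure of $H_{\omega,[1,q]}$, and let $N_{q,\omega}(x)=\nu_{q,\omega}((-\infty,x])$. The density of states measure $dN$ is defined by $\int f\,dN=\int_{\TT^d}\langle e_0,f(H_\omega)e_0\rangle\,d\omega$, and $N$ is its distribution function.

The following facts are standard; see \cite{AS83,DF22}. For every $\alpha$, the measure $dN$ is the weak limit of $\int\nu_{q,\omega}\,d\omega$, and its support is $\Sigma$. The set $\Sigma$ depends continuously on $(\alpha,g)\in\TT^d\times C(\TT^d)$ in the Hausdorff metric. If $\alpha$ is minimal, then $\nu_{q,\omega}\to dN$ weakly, uniformly in $\omega$, and the Lyapunov exponent is given by the Thouless formula
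\begin{equation}\label{e.thouless}
L(E)=\int\log\frac{|x-E|}{h}\,dN(x).
\end{equation}
We will need a truncated version of this integral. For a probability measure $\nu$ on $[-3,3]$ and $0<\delta\le1$, put
$$
f_{\delta,E}(x)=\log\frac{\max\{|x-E|,\delta\}}{h},\qquad\Lambda_\delta(\nu,E)=\int f_{\delta,E}\,d\nu .
$$
If $|E|\le4$, then $f_{\delta,E}\le\Gamma$ on $[-3,3]$ and $\Var f_{\delta,E}\le2\log(7/\delta)$.

\subsection{Gap Labels}

For real $E\notin\Sigma$, let $\psi_\omega$ be the Weyl solution. This is the non-zero real solution of $H_\omega\psi=E\psi$ that is square-summable at $+\infty$; it is unique up to a factor. Let $U_n(\omega)$ be the number of eigenvalues of $H_{\omega,[1,n]}$ greater than $E$, with $U_0=0$. We need the following form of gap labelling \cite{J86}, and include the proof because $\alpha$ is not assumed to be minimal.

\begin{lem}\label{l.label}
Let $E\in\R\setminus\Sigma$. There are a continuous function $S:\R^d\to\R$, a vector $k\in\Z^d$, and $p\in\Z$ such that:
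\begin{enumerate}[label={\rm(\alph*)}]
\item $(\psi_\omega(1),\psi_\omega(0))$ is parallel to $(\cos\pi S(\omega),\sin\pi S(\omega))$;
\item $S(\omega+m)=S(\omega)+k\cdot m$ for $m\in\Z^d$;
\item $|S(\omega+n\alpha)-S(\omega)+np-U_n(\omega)|\le2$ for all $\omega$ and all $n\ge0$;
\item $N(E)=1-k\cdot\alpha-p$.
\end{enumerate}
In particular, a given $k$ occurs in at most two components of $\R\setminus\Sigma$.
\end{lem}

\begin{proof}
The resolvent $G=(H_\omega-E)^{-1}$ is norm continuous in $\omega$. For $j=0,-1$, the vector $(G(1,j),G(0,j))$ is a multiple of $(\psi_\omega(1),\psi_\omega(0))$. If it vanishes for $j=0$, then $G(0,-1)=G(-1,0)=1/h$, so it does not vanish for $j=-1$. Hence the direction of $(\psi_\omega(1),\psi_\omega(0))$ is continuous on $\TT^d$. A lift $S$ satisfies (a) and (b).

The one-step transfer matrix for the potential value $v$ is
$$
\begin{bmatrix}(E-v)/h&-1\\1&0\end{bmatrix}=\begin{bmatrix}1&(E-v)/h\\0&1\end{bmatrix}\begin{bmatrix}0&-1\\1&0\end{bmatrix}.
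$$
Parametrize directions by $\R/\Z$ as in (a). Lift the rotation to $x\mapsto x+1/2$, and the shear to the map of $\R$ that fixes the integers. Their composition $F_v$ is increasing, commutes with $x\mapsto x+1$, and depends continuously on $v$. The function $F_{g(\omega+\alpha)}(S(\omega))-S(\omega+\alpha)$ is continuous and integer-valued, so it is a constant $p$. With $F^{(n)}=F_{g(\omega+n\alpha)}\circ\dots\circ F_{g(\omega+\alpha)}$ we get $F^{(n)}(S(\omega))=S(\omega+n\alpha)+np$.

For $n\ge1$, the number $F^{(n)}(0)$ is a continuous, strictly decreasing function of the energy. It tends to $0$ as the energy tends to $+\infty$, and it lies in $\frac12+\Z$ exactly at the eigenvalues of $H_{\omega,[1,n]}$. Therefore $|F^{(n)}(0)-U_n(\omega)|\le1/2$. Since $|F^{(n)}(x)-x-F^{(n)}(0)|<1$ for all $x$, (c) follows.

To get (d), integrate (c) over $[0,1]^d$, use that $S(\omega)-k\cdot\omega$ is periodic, divide by $n$, and let $n\to\infty$. Finally, $N$ takes values in $[0,1]$, and it takes different values on different components of $\R\setminus\Sigma$ because $dN$ has support $\Sigma$.
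\end{proof}

\section{Eigenvalue Distributions on All Length Scales}\label{sec:scales}

In this section and the next we fix $t\in(0,1]$, put
$$
a=t/12,
$$
and fix a modulus $w$ of order $144/t=12/a$. Constants, and the meaning of ``sufficiently small'', depend only on $d$, $t$, and $w$, and in Section~\ref{sec:gaps} also on a parameter $\beta$. They never depend on $\alpha$, $h$, or $g\in\calG_w$.

Without an arithmetic condition there is no rate of convergence for $\nu_{q,\omega}$. The following statement takes its place.

\begin{prop}\label{p.classes}
For every sufficiently small $\delta>0$, the integers $q\ge1/\delta$ can be partitioned into at most $C\delta^{-2a}$ sets, called \emph{$\delta$-classes}, so that for $q,q'$ in the same class,
\begin{equation}\label{e.class}
N_{q,\omega}(x)\le N_{q',\omega}(x+\delta)+\delta^a/8\qquad\text{for all }\omega\in\TT^d,\ x\in\R .
\end{equation}
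\end{prop}

We write $\|x\|$ for the distance from $x\in\R$ to $\Z$.

\begin{lem}\label{l.lattice}
Let $K\in\N$ and $\rho=(d+2)!\,(2dK)^{d+1}$. The non-zero values of $\|k\cdot\alpha\|$, for $k\in\Z^d$ with $|k|\le K$, are contained in at most $d+1$ intervals of the form $[x/\rho,x]$.
\end{lem}

\begin{proof}
Otherwise, choosing values greedily from the top, we find $k_1,\dots,k_{d+2}$ such that the numbers $x_i=\|k_i\cdot\alpha\|$ are positive and $x_i>\rho x_{i+1}$. Write $x_i=|k_i\cdot\alpha-m_i|$ with $m_i\in\Z$, so that $|m_i|\le2dK$. The vectors $(k_i,m_i)\in\Z^{d+1}$ are linearly dependent. By Cramer's rule they satisfy a non-trivial relation with integer coefficients $|c_i|\le(d+1)!\,(2dK)^{d+1}$. Thus $\sum_i\pm c_ix_i=0$. If $c_i$ is the first non-zero coefficient, then $i\le d+1$ and $x_i\le\rho x_{i+1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.classes}]
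Given $x$, let $\varphi$ be the continuous function that equals $1$ on $(-\infty,x]$, equals $0$ on $[x+\delta,\infty)$, and is affine in between. It suffices to find classes, independent of $x$ and $\omega$, on each of which $\int\varphi\,d\nu_{q,\omega}$ varies by at most $\delta^a/8$.

Put $b=\lceil\delta^{-2a}\rceil$ and
$$
u(\omega)=\int\varphi\,d\nu_{b,\omega},\qquad A_qu(\omega)=\frac1q\sum_{n=0}^{q-1}u(\omega+n\alpha).
$$
Fix a residue class modulo $b$. The blocks $[n+1,n+b]\subseteq[1,q]$ with $n$ in that class cover all but at most $2b$ sites, and they are decoupled by cutting at most $q/b+1$ bonds. Apply \eqref{e.rank} and average over the residue classes. For $q\ge1/\delta$ this gives
\begin{equation}\label{e.birkhoff}
\Bigl|\int\varphi\,d\nu_{q,\omega}-A_qu(\omega)\Bigr|\le\frac2b+\frac{5b}{q}\le C\delta^{2a}.
\end{equation}

We have $0\le u\le1$ and $|u(\omega)-u(\omega')|\le w(|\omega-\omega'|)/\delta$. Let $K=\lceil\exp(\delta^{-a})\rceil$, and let $u_K(\omega)=\sum_{|k|\le K}c_ke^{2\pi ik\cdot\omega}$ be the Fej\'er mean of $u$. Then $|c_k|\le1$. The Fej\'er kernel has mass at most $CK^{-1/2}$ outside $\{|y|\le K^{-1/2}\}$, so
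\begin{equation}\label{e.fejer}
\|u-u_K\|_\infty\le\delta^{-1}w(K^{-1/2})+CK^{-1/2}\le C\delta^{11}.
\end{equation}
The operator $A_q$ multiplies the $k$th mode by a number $D$ with $|D-1|\le\pi q\|k\cdot\alpha\|$ and $|D|\le(2q\|k\cdot\alpha\|)^{-1}$. Let $R=K^{d+1}$. If $q\|k\cdot\alpha\|\notin[1/R,R]$ for all $|k|\le K$, it follows that
\begin{equation}\label{e.modes}
\Bigl|A_qu_K(\omega)-\sum_{|k|\le K,\ q\|k\cdot\alpha\|<1/R}c_ke^{2\pi ik\cdot\omega}\Bigr|\le C/K .
\end{equation}

By Lemma~\ref{l.lattice}, the real numbers $q>0$ for which $q\|k\cdot\alpha\|\in[1/R,R]$ for some $|k|\le K$ lie in at most $d+1$ intervals of the form $[z,\rho R^2z]$. The complement of these intervals in $(0,\infty)$ has at most $d+2$ components, and on each of them the sum in \eqref{e.modes} does not depend on $q$. We let each component define one class. By \eqref{e.birkhoff}--\eqref{e.modes}, the integral $\int\varphi\,d\nu_{q,\omega}$ varies by at most $C\delta^{2a}$ on such a class.

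The intervals $[z,\rho R^2z]$ can be covered by $C\delta^{-a}\log K\le C\delta^{-2a}$ intervals of the form $[z',(1+\delta^a/20)z']$, which define the remaining classes. Since $0\le u\le1$, the average $A_qu(\omega)$ varies by at most $\delta^a/20$ on each of them. Together with \eqref{e.birkhoff}, this proves the claim for small $\delta$.
\end{proof}

For dyadic $\delta$, let $T_\omega(\delta)$ be the set of $E\in\R$ for which there are a dyadic $\delta'\le\delta$ and an integer $q\ge1/\delta'$ with $\nu_{q,\omega}([E-\delta',E+\delta'])>(\delta')^a$.

\begin{cor}\label{c.cluster}
For every sufficiently small dyadic $\delta$ and every $\omega$, we have $\calH^t(T_\omega(\delta))\le C\delta^{t-3a}$.
\end{cor}

\begin{proof}
Fix $\delta'$, a $\delta'$-class, and an element $q^*$ of it. If $\nu_{q,\omega}([E-\delta',E+\delta'])>(\delta')^a$ for some $q$ in the class, then \eqref{e.class} gives $\nu_{q^*,\omega}([E-2\delta',E+2\delta'])\ge\frac34(\delta')^a$. A set of such $E$ with mutual distances greater than $4\delta'$ has at most $2(\delta')^{-a}$ elements. So all such $E$ lie in $2(\delta')^{-a}$ intervals of length $8\delta'$. Now sum over the classes and over dyadic $\delta'\le\delta$.
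\end{proof}

\section{Covering the Gaps}\label{sec:gaps}

All the results of the introduction follow from the next estimate, which holds for every $\alpha$. Put
$$
\kappa=\frac{t}{2d(d+2)} .
$$

\begin{thm}\label{t.key}
For every $\beta\in(0,1]$ there are $\delta_*>0$ and $C$, depending only on $d,t,w,\beta$, with the following property. Let $\delta_0\le\delta_*$ be dyadic, and let $\eta_0\in(0,1)$ satisfy $w(\eta_0^\kappa)\le\delta_0^4$. Let $Y$ be the set of $E\in\R$ such that
\begin{enumerate}[label={\rm(\alph*)}]
\item $0<\dist(E,\Sigma)\le\eta_0$,
\item $\Lambda_{\delta_0}(\nu_{q,\omega},E)\ge\beta\Gamma$ for all $\omega\in\TT^d$ and all $q\ge\log(1/\eta_0)$.
\end{enumerate}
Then $\calH^t(Y)\le C\delta_0^{t/2}$.
\end{thm}

\subsection{Choice of Scales}

Let $E\in Y$, and note that $|E|\le4$. Let $\eta$ be the dyadic number with $\eta\le\dist(E,\Sigma)<2\eta$, and put
$$
r=\log(1/\eta),\qquad\ell=\lceil r^2\rceil,\qquad\tau=\eta^\kappa .
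$$
Let $\sigma$ be the smallest dyadic number with $\sigma^4\ge w(\tau)$. Since $w$ is a modulus of order $12/a$,
\begin{equation}\label{e.sigma}
\eta^{1/4}\le\tau^{1/4}\le\sigma\le\delta_0,\qquad\sigma^a\le Cr^{-3}.
\end{equation}
We also have $\eta\le\eta_0\le\delta_0\le\delta_*$. So by decreasing $\delta_*$ we can make $r$ as large, and $\sigma$ and $\ell\sigma^a$ as small, as we wish. We do so without further comment.

By Dirichlet's theorem, some multiple $q=q'\ell/\sigma$ with $1\le q'\le\lceil1/\tau\rceil^d$ has $q\alpha$ within $\tau$ of $\Z^d$. Fix one such $q$ for each $\eta$. As $\ell\le1/\sigma$,
\begin{equation}\label{e.q}
\ell\mid q,\qquad\max\{\ell,1/\sigma\}\le q\le2^d\tau^{-d-1},\qquad\dist(q\alpha,\Z^d)\le\tau .
\end{equation}
In particular, condition (b) applies to this $q$. When several energies are involved we write $\sigma(E)$ and $q(E)$.

\begin{defin}
The energy $E\in Y$ is \emph{light at} $\omega$ if
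$$
\nu_{q,\omega}([E-\delta,E+\delta])\le\delta^a\qquad\text{for all dyadic }\delta\in[\sigma,\delta_0].
$$
\end{defin}

\subsection{Barriers}

Let $S$, $k$, $p$ be the objects that Lemma~\ref{l.label} associates with $E$, and put
$$
\Phi_y(\omega)=S(\omega+y)-S(\omega).
$$
We will show that lightness prevents the Weyl solution from turning at some site of $[0,q]$.

\begin{prop}\label{p.barrier}
If $E\in Y$ is light at $\omega$, then there is an integer $n\in[0,q]$ such that $|\Phi_y(\omega+n\alpha)|<1$ for all $|y|\le\tau$.
\end{prop}

For an interval $B$ with at least two sites and $\zeta\in\{-h,0,h\}$, let $H^\zeta_{\omega,B}$ be obtained from $H_{\omega,B}$ by adding $\zeta$ to the first and last diagonal entries. Its spectrum lies in $[-3,3]$. The freedom to choose $\zeta$ will let us avoid eigenvalues that are created by the boundary.

\begin{lem}\label{l.three}
Let $0<\xi\le1$. Suppose that each of the three matrices $H^\zeta_{\omega,B}$ has an eigenvalue within $\xi$ of $E$. Then there is a unit vector $u$ supported in $B$ with $\|(H_\omega-E)u\|\le5\sqrt\xi$.
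\end{lem}

\begin{proof}
Let $E_\zeta$ be these eigenvalues and $u_\zeta$ real unit eigenvectors. Let $v_\zeta\in\R^2$ consist of the values of $u_\zeta$ at the two ends of $B$. Then
$$
(\zeta-\zeta')\langle v_\zeta,v_{\zeta'}\rangle=(E_\zeta-E_{\zeta'})\langle u_\zeta,u_{\zeta'}\rangle,
$$
so $|\langle v_\zeta,v_{\zeta'}\rangle|\le2\xi/h$ for $\zeta\ne\zeta'$. Among any three vectors in the plane there are two with $|\langle v,v'\rangle|\ge\frac12\|v\|\|v'\|$. Hence $\|v_\zeta\|^2\le4\xi/h$ for some $\zeta$. For this $\zeta$,
$$
\|(H_\omega-E)u_\zeta\|\le\xi+2h\|v_\zeta\|\le5\sqrt\xi .\qedhere
$$
\end{proof}

\begin{lem}\label{l.avoid}
Suppose that $\dist(E,\Sigma)\ge\eta$ and $|\det(H^\zeta_{\omega,[1,\ell]}-E)|>2h^\ell/\eta$. Then $h\psi_\omega(0)\ne\zeta\psi_\omega(1)$.
\end{lem}

\begin{proof}
Write $\psi=\psi_\omega$ and suppose that $h\psi(0)=\zeta\psi(1)$. Then $\psi(1)\ne0$. Let $\phi\in\ell^2(\Z)$ equal $\psi$ on $[1,\infty)$ and $0$ elsewhere. Since $(H_\omega-E)\phi=h\psi(1)e_0-h\psi(0)e_1$, we have $\|\phi\|\le\sqrt2\,|\psi(1)|/\eta$. Moreover,
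$$
(H^\zeta_{\omega,[1,\ell]}-E)\,\psi|_{[1,\ell]}=\bigl(\zeta\psi(\ell)-h\psi(\ell+1)\bigr)e_\ell .
$$
Cramer's rule now gives
$$
|\psi(1)|\le\frac{h^{\ell-1}\cdot\sqrt2\,h\|\phi\|}{|\det(H^\zeta_{\omega,[1,\ell]}-E)|}<|\psi(1)|,
$$
which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.barrier}]
Put $\xi=\sigma^3$ and $f=f_{\xi,E}$. By \eqref{e.sigma}, $\Var f\le2r$. Lightness gives
\begin{align*}
\Lambda_{\delta_0}(\nu_{q,\omega},E)-\int f\,d\nu_{q,\omega}
&=\int_\xi^{\delta_0}\nu_{q,\omega}((E-s,E+s))\,\frac{ds}{s}\\
&\le2\sigma^a\log\frac1\sigma+\frac{(2\delta_0)^a}{a}\le\frac\beta4 .
\end{align*}
Hence $\int f\,d\nu_{q,\omega}\ge\frac34\beta\Gamma$ by condition (b).

Cut $[1,q]$ into $m=q/\ell$ consecutive blocks $B$ of length $\ell$. By \eqref{e.rank},
$$
\frac1m\sum_B\tr f(H_{\omega,B})\ge\tfrac34\beta\Gamma\ell-4r\ge\tfrac23\beta\Gamma\ell .
$$
Each term of the sum is at most $\Gamma\ell$. Therefore at least $\beta m/6$ blocks satisfy
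\begin{equation}\label{e.goodblock}
\tr f(H_{\omega,B})\ge\tfrac12\beta\Gamma\ell .
\end{equation}

Call a block \emph{resonant} if it satisfies the hypothesis of Lemma~\ref{l.three}, and let $u_B$ be the vector provided by that lemma. The vectors $u_B$ are orthonormal, and each site belongs to the support of at most two of the vectors $(H_{\omega,[1,q]}-E)u_B$. So every $u$ in their span satisfies
$$
\|(H_{\omega,[1,q]}-E)u\|^2\le50\xi\|u\|^2\le\sigma^2\|u\|^2 .
$$
It follows that the number of resonant blocks is at most
$$
q\,\nu_{q,\omega}([E-\sigma,E+\sigma])\le m\ell\sigma^a<\beta m/6 .
$$

We can thus choose a block $B=[n+1,n+\ell]$ that satisfies \eqref{e.goodblock}, and a value of $\zeta$ for which $H^\zeta_{\omega,B}$ has no eigenvalue within $\xi$ of $E$. By \eqref{e.rank},
$$
\log\frac{|\det(H^\zeta_{\omega,B}-E)|}{h^\ell}=\tr f(H^\zeta_{\omega,B})\ge\tfrac12\beta\ell-4r .
$$
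Replacing $\omega$ by $\omega+y$ with $|y|\le\tau$ moves each eigenvalue by at most $w(\tau)\le\sigma\xi$. This multiplies the absolute value of the determinant by at least $(1-\sigma)^\ell\ge1/2$. Since $\ell\ge r^2$, we conclude that
$$
|\det(H^\zeta_{\omega+n\alpha+y,[1,\ell]}-E)|>2h^\ell/\eta\qquad\text{for all }|y|\le\tau .
$$
By Lemma~\ref{l.avoid}, the continuous function $y\mapsto S(\omega+n\alpha+y)$ on the cube $|y|\le\tau$ omits a coset of $\Z$. Its values therefore lie in an open interval of length one.
\end{proof}

\subsection{Two Consequences of Lightness}

Suppose that $E$ is light at $\omega$, and let $n$ be as in Proposition~\ref{p.barrier}. Apply Lemma~\ref{l.label}(c) at $\omega$ and at $\omega+y$, and subtract. This gives
\begin{equation}\label{e.flux}
|\Phi_y(\omega)+U_n(\omega+y)-U_n(\omega)|\le5\qquad\text{for all }|y|\le\tau .
\end{equation}

\begin{lem}\label{l.alllight}
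Let $Y_0$ be the set of $E\in Y$ that are light at every phase. Then $\calH^t(Y_0)\le C\eta_0^{t/2}$.
\end{lem}

\begin{proof}
For $E\in Y_0$, \eqref{e.flux} gives $|\Phi_y(\omega)|\le q+5$ for all $\omega$ and all $|y|\le\tau$. Each coordinate loop of $\TT^d$ can be traversed in $\lceil1/\tau\rceil$ steps of size at most $\tau$. Hence, by Lemma~\ref{l.label}(b) and \eqref{e.q},
$$
|k|\le(q+5)\lceil1/\tau\rceil\le C\tau^{-d-2}.
$$
By the last assertion of Lemma~\ref{l.label}, the elements of $Y_0$ with a given value of $\eta$ lie in at most $C\tau^{-d(d+2)}=C\eta^{-t/2}$ components of $\R\setminus\Sigma$. In each component they lie in two intervals of length $\eta$. Summing $C\eta^{-t/2}\eta^t$ over dyadic $\eta\le\eta_0$ completes the proof.
\end{proof}

The next lemma is where the almost period $q$ is used. It says that the proportion of eigenvalues below $E$ is essentially the same at all phases at which $E$ is light.

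\begin{lem}\label{l.pin}
For each $E\in Y$ there is $J(E)\in[0,1]$ such that, whenever $E$ is light at $\omega$,
$$
N_{q,\omega}(E-\sigma)-\frac{11}q\le J(E)\le N_{q,\omega}(E+\sigma)+\frac{11}q .
$$
\end{lem}

\begin{proof}
Write $q\alpha=m+y$ with $m\in\Z^d$ and $|y|\le\tau$. Put $j=k\cdot m+qp$, which does not depend on $\omega$. Parts (b) and (c) of Lemma~\ref{l.label} give $|\Phi_y(\omega)+j-U_q(\omega)|\le2$. If $E$ is light at $\omega$, then \eqref{e.flux} yields
$$
\bigl|j-\bigl(U_q(\omega)-U_n(\omega)+U_n(\omega+y)\bigr)\bigr|\le7 .
$$
Let $X$ be obtained from $H_{\omega,[1,q]}$ by replacing $\omega$ with $\omega+y$ in the first $n$ diagonal entries. Cut the bond between $n$ and $n+1$ in both matrices. This shows that the number of eigenvalues of $X$ greater than $E$ differs from $U_q(\omega)-U_n(\omega)+U_n(\omega+y)$ by at most $4$, and hence from $j$ by at most $11$. Since $\|X-H_{\omega,[1,q]}\|\le w(\tau)\le\sigma$, the number $1-j/q$ satisfies the asserted inequalities. So does the point of $[0,1]$ nearest to it, which we take as $J(E)$.
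\end{proof}

\subsection{Clusters Cannot Cross Gaps}

\begin{proof}[Proof of Theorem~\ref{t.key}]
In view of Lemma~\ref{l.alllight} and $\eta_0\le\delta_0$, it remains to cover $Y\setminus Y_0$. For $E$ in this set, let $\delta(E)$ be the \emph{largest} dyadic $\delta\in[\sigma(E),\delta_0]$ such that
\begin{equation}\label{e.heavy}
\nu_{q(E),\omega}([E-\delta,E+\delta])>\delta^a
\end{equation}
for some $\omega$. Note that $q(E)\ge1/\sigma(E)\ge1/\delta(E)$.

Fix a dyadic $\delta\le\delta_0$. Sort the energies with $\delta(E)=\delta$ according to the $\delta$-class of $q(E)$, and according to which of $C\delta^{-a}$ intervals of length $\delta^a/4$ contains $J(E)$. This produces at most $C\delta^{-3a}$ groups. We claim that each group $Z$ satisfies
\begin{equation}\label{e.group}
\calH^t(Z)\le C\delta^{t-3a}.
\end{equation}
Since $t-6a=t/2$, summing \eqref{e.group} over the groups and over $\delta$ will prove the theorem.

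Let $E\in Z$, write $q=q(E)$, and choose $\omega$ satisfying \eqref{e.heavy}. Suppose that there are $E_-,E_+\in Z$, both light at this $\omega$, with $E_-<E-3\delta$ and $E_+>E+3\delta$. Put $\varepsilon=\delta^a/8$. Then $\sigma(E_\pm)\le\delta$ and $11/q(E_\pm)\le11\delta\le\varepsilon$. Lemma~\ref{l.pin} and \eqref{e.class} give
\begin{align*}
J(E_-)&\le N_{q(E_-),\omega}(E_-+\delta)+\varepsilon\le N_{q,\omega}(E_-+2\delta)+2\varepsilon,\\
J(E_+)&\ge N_{q(E_+),\omega}(E_+-\delta)-\varepsilon\ge N_{q,\omega}(E_+-2\delta)-2\varepsilon .
\end{align*}
Therefore
$$
J(E_+)-J(E_-)\ge\nu_{q,\omega}([E-\delta,E+\delta])-4\varepsilon>\delta^a/2 ,
$$
which contradicts the definition of $Z$.

So at least one of the two sets
$$
Z\cap(-\infty,E-3\delta),\qquad Z\cap(E+3\delta,\infty)
$$
contains no energy that is light at $\omega$. If $E'\in Z$ is not light at $\omega$, then $\nu_{q(E'),\omega}([E'-\delta',E'+\delta'])>(\delta')^a$ for some dyadic $\delta'\in[\sigma(E'),\delta_0]$. The maximality of $\delta(E')=\delta$ forces $\delta'\le\delta$, and we have $q(E')\ge1/\delta'$. Thus $E'\in T_\omega(\delta)$. By Corollary~\ref{c.cluster}, one of the two displayed sets has content at most $C\delta^{t-3a}$.

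Let $Z_-$ be the set of $E\in Z$ for which the first set obeys this bound, and let $Z_+=Z\setminus Z_-$. If $Z_-$ is non-empty, pick $E\in Z_-$ within $\delta$ of $\sup Z_-$. Then
$$
Z_-\subseteq\bigl(Z\cap(-\infty,E-3\delta)\bigr)\cup[E-3\delta,E+\delta],
$$
and so $\calH^t(Z_-)\le C\delta^{t-3a}$. The symmetric argument, using $\inf Z_+$, gives the same bound for $Z_+$. This proves \eqref{e.group}.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Large Coupling}

\begin{proof}[Proof of Theorem~\ref{t.large}]
Dividing the operator by $M\lambda$, we obtain \eqref{e.H} with $h=1/(M\lambda)$ and a sampling function in $\calG_w$, which we again call $g$. Here $w(s)=s^\gamma$ in the H\"older case. In the log-H\"older case we take $M$ large enough and $w(s)=\max\{s,(\log(e/s))^{-144}\}$. By adjusting the constant we may assume that $h$ is small.

We apply Theorem~\ref{t.key} with $t=1$, $\beta=1/2$, and $\eta_0=2h$. Let $\delta_0$ be the smallest dyadic number with $\delta_0^4\ge w(\eta_0^\kappa)$. For small $h$ we have $h^{1/4}\le\delta_0\le\delta_*$. Condition (b) then holds at every energy, because
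$$
f_{\delta_0,E}\ge\log(\delta_0/h)\ge\tfrac34\log(1/h)\ge\Gamma/2 .
$$
If $E=g(\omega)$, then $\|(H_\omega-E)e_0\|=\sqrt2\,h$, so $\dist(E,\Sigma)\le\eta_0$. Hence $g(\TT^d)\setminus\Sigma\subseteq Y$, and
$$
\Leb\bigl(g(\TT^d)\setminus\Sigma\bigr)\le C\delta_0^{1/2}\le Cw\bigl((2h)^\kappa\bigr)^{1/8}.
$$
The right-hand side is at most $Ch^{c}$ in the H\"older case, and at most $C(\log(1/h))^{-18}$ in the log-H\"older case. Finally, $g(\TT^d)$ is an interval of length $\osc g$, and $\Sigma\subseteq g(\TT^d)+[-2h,2h]$. Multiplying by $M\lambda$ gives all the assertions.
\end{proof}

\subsection{Positive Lyapunov Exponents}

At arbitrary coupling, condition (b) of Theorem~\ref{t.key} comes from the following lemma. Primes refer to the operator \eqref{e.H} with $(\alpha,g)$ replaced by $(\alpha',g')$.

\begin{lem}\label{l.coarse}
Fix a minimal $\alpha$, a modulus $w$ of positive order, and $h,\beta,\delta_0\in(0,1]$. There are $q_0\in\N$ and $\varepsilon>0$ with the following property. If $g,g'\in\calG_w$, $\|g-g'\|_\infty<\varepsilon$, $|\alpha-\alpha'|<\varepsilon$, $|E|\le4$, and $\Lambda_{\delta_0}(dN,E)>3\beta\Gamma$, then
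$$
\Lambda_{\delta_0}(\nu'_{q,\omega},E)\ge\beta\Gamma\qquad\text{for all }\omega\in\TT^d,\ q\ge q_0 .
$$
\end{lem}

\begin{proof}
For each $g$ and $E$, we have $\Lambda_{\delta_0}(\nu_{b,\omega},E)\to\Lambda_{\delta_0}(dN,E)$ as $b\to\infty$, uniformly in $\omega$. These quantities are $\delta_0^{-1}$-Lipschitz in $g$ and in $E$. By compactness, the convergence is uniform in $(g,E)\in\calG_w\times[-4,4]$ as well.

Fix $b$ so large that the error is at most $\beta\Gamma/2$ and $4\log(7/\delta_0)/b\le\beta\Gamma/2$. For small $\varepsilon$, the matrices $H_{\omega,[1,b]}$ and $H'_{\omega,[1,b]}$ are so close that $\Lambda_{\delta_0}(\nu'_{b,\omega},E)\ge2\beta\Gamma$ for all $\omega$ and all $E$ as in the statement. Cut $[1,q]$ into blocks of length $b$ and one shorter block, and apply \eqref{e.rank}. This gives $\Lambda_{\delta_0}(\nu'_{q,\omega},E)\ge\frac32\beta\Gamma-O(b/q)$, where the implied constant depends only on $h$ and $\delta_0$.
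\end{proof}

Note that $\Lambda_{\delta_0}(dN,E)$ is continuous in $E$, and is at least $L(E)$ by \eqref{e.thouless}.

\begin{proof}[Proof of Theorem~\ref{t.density}]
Pass to \eqref{e.H} with $w(s)=s^\gamma$, which is a modulus of every order. Fix $\beta,t\in(0,1)$ and put $\theta=\sqrt t$. For each sufficiently small dyadic $\delta_0$, consider the open set
$$
\mathcal O=\{E\in(-4,4):\Lambda_{\delta_0}(dN,E)>3\beta\Gamma\}.
$$
Take $q_0$ from Lemma~\ref{l.coarse}, and choose $\eta_0$ with $w(\eta_0^\kappa)\le\delta_0^4$ and $\log(1/\eta_0)\ge q_0$. By Theorem~\ref{t.key}, the set $\{E\in\mathcal O:0<\dist(E,\Sigma)\le\eta_0\}$ is covered by open intervals $I_i$ with
$$
\sum_i|I_i|^t\le C\delta_0^{t/2}\le1 .
$$
Let $X(\delta_0)$ be the union of the $|I_i|^\theta$-neighborhoods of the intervals $I_i$. Then
$$
\calH^\theta(X(\delta_0))\le\sum_i\bigl(3|I_i|^\theta\bigr)^\theta\le3C\delta_0^{t/2}.
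$$
So $X_{\beta,t}=\bigcap_{\delta_0}X(\delta_0)$ has Hausdorff dimension at most $\sqrt t$.

Let $E\in\Sigma\setminus X_{\beta,t}$ with $L(E)>3\beta\Gamma$, and choose $\delta_0$ with $E\notin X(\delta_0)$. Then $E\in\mathcal O$. Hence, for small $s$, the set $(E-s,E+s)\setminus\Sigma$ is covered by the intervals $I_i$. Every $I_i$ that meets $(E-s,E+s)$ has $|I_i|^\theta\le s$. Therefore
$$
\Leb\bigl((E-s,E+s)\setminus\Sigma\bigr)\le s^{(1-t)/\theta}\sum_i|I_i|^t\le s^{(1-t)/\sqrt t}.
$$

Now put
$$
\mathcal E=\bigcup_{j\ge2}\ \bigcup_{m\ge2}\ \bigcap_{i\ge m}X_{1/j,\,1/i}.
$$
This is a countable union of sets of dimension zero. If $E\in\Sigma\setminus\mathcal E$ and $L(E)>0$, choose $\beta=1/j$ with $L(E)>3\beta\Gamma$. Then $E\notin X_{\beta,t}$ for arbitrarily small $t$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
Part (a) holds because a null set has no density points. For (b), normalize as in the proof of Theorem~\ref{t.large}. By \eqref{e.thouless} and Jensen's inequality,
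$$
\int_{-1}^1e^{-L(E)/2}\,dE\le h^{1/2}\int\!\!\int_{-1}^1|x-E|^{-1/2}\,dE\,dN(x)\le4h^{1/2}.
$$
So the set of $E\in[-1,1]$ with $L(E)<\frac12\log(1/h)$ has measure at most $4h^{1/4}$. Since $1/h\ge\lambda$ and $c<1/4$, the claim follows from Theorem~\ref{t.large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cont}]
We first show that for all $\gamma\in(0,1]$, $M\ge1$, and $\varepsilon_1>0$ there is $\varepsilon>0$ such that
\begin{equation}\label{e.lsc}
\Leb\bigl((\Sigma_{\alpha,g}\setminus\Sigma_{\alpha',g'})\cap\{L_{\alpha,g}>\varepsilon_1\}\bigr)\le\varepsilon_1
\end{equation}
whenever $\|g\|_{C^\gamma},\|g'\|_{C^\gamma}\le M$, $\|g-g'\|_\infty<\varepsilon$, and $|\alpha-\alpha'|<\varepsilon$.

Pass to \eqref{e.H} with $h=1/M$ and $w(s)=s^\gamma$, and take $t=1$. Choose $\beta$ with $3\beta\Gamma\le\varepsilon_1$, and then a dyadic $\delta_0\le\delta_*$ with $MC\delta_0^{1/2}\le\varepsilon_1$, where $C$ is the constant of Theorem~\ref{t.key}. Take $q_0$ and $\varepsilon$ from Lemma~\ref{l.coarse}, and choose $\eta_0$ with $w(\eta_0^\kappa)\le\delta_0^4$ and $\log(1/\eta_0)\ge q_0$. The spectrum is uniformly continuous on the compact set $\TT^d\times\calG_w$. So after decreasing $\varepsilon$ we may assume that $\Sigma$ and $\Sigma'$ are within $\eta_0$ of each other in the Hausdorff metric. Then $(\Sigma\setminus\Sigma')\cap\{L>\varepsilon_1\}$ is contained in the set $Y$ that Theorem~\ref{t.key} associates with $(\alpha',g')$. This proves \eqref{e.lsc}.

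In the situation of (a), the sets $\Sigma_{\alpha_n,g_n}$ converge to the compact set $\Sigma_{\alpha,g}$ in the Hausdorff metric, so $\Leb(\Sigma_{\alpha_n,g_n}\setminus\Sigma_{\alpha,g})\to0$. The other half of the symmetric difference is controlled by \eqref{e.lsc}, because $\Leb(\Sigma_{\alpha,g}\cap\{0<L_{\alpha,g}\le\varepsilon_1\})\to0$ as $\varepsilon_1\to0$.

For (b), choose $n_j$ so that \eqref{e.lsc} holds with $\gamma=1/j$, $M=j$, $\varepsilon_1=2^{-j}$, $\alpha'=\alpha_{n_j}$, and $g'=g$. Every H\"older continuous $g$ satisfies $\|g\|_{C^{1/j}}\le j$ for all large $j$. By the Borel--Cantelli lemma, almost every $E\in\Sigma_{\alpha,g}$ with $L_{\alpha,g}(E)>0$ belongs to $\Sigma_{\alpha_{n_j},g}$ for all large $j$. By Hausdorff convergence, an energy outside $\Sigma_{\alpha,g}$ belongs to only finitely many of these sets.
\end{proof}

\section{A Discussion of the Hypotheses}\label{sec:disc}

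\subsection{Where the Assumptions Enter}

The connectedness of $\TT^d$ and the continuity of $g$ are what make the labels $k$ and $p$, and hence the number $J(E)$, independent of the phase. This is the step that is unavailable for the subshifts of \cite{CDFG22,DL06b}, whose phase spaces are totally disconnected. The finite dimension of the torus is used in Lemma~\ref{l.lattice}, in the choice of the almost period, and in counting labels. The modulus of continuity is used quantitatively only in \eqref{e.fejer} and \eqref{e.sigma}. We have not tried to optimize the order $144$, and our method gives no information about a general continuous $g$.

\subsection{Remaining Questions}

Suppose that $g$ is H\"older continuous, $\alpha$ is minimal, and $L_{\alpha,g}>0$ on $\Sigma_{\alpha,g}\cap I$ for an open interval $I$. By Theorem~\ref{t.density}, this set either has positive Lebesgue measure or has Hausdorff dimension zero. We do not know whether the second alternative can occur with $\Sigma_{\alpha,g}\cap I\neq\emptyset$. It is excluded, for example, when the integrated density of states is H\"older continuous on $I$.

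It would also be interesting to determine the true size of the error in Theorem~\ref{t.large}. For the almost Mathieu operator with irrational frequency and $\lambda\ge1$, one has $\lambda\osc g-\Leb(\Sigma_{\alpha,\lambda g})=4$. One may ask which regularity of $g$ forces this difference to stay bounded as $\lambda\to\infty$.

\end{document}
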